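\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\boldsymbol\varepsilon}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\ba}{\mathbf a}
\newcommand{\bw}{\mathbf w}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\bff}{\mathbf f}

\title{Continued fractions and algebraic independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

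The partial quotients of a real algebraic number of degree at least three are expected to follow no simple rule. Even their unboundedness, a question going back to Khintchine \cite{Kh}, is unknown, and progress has come from showing that continued fractions which do follow a simple rule are transcendental. After the work of Maillet \cite{Mai}, Baker \cite{Ba}, Davison \cite{Da}, Queff\'elec \cite{Qu} and others \cite{ADQZ}, Adamczewski and Bugeaud \cite{AB2} brought the Subspace Theorem into the subject. With Davison \cite{ABD}, they deduced the transcendence of Davison's continued fractions, of the Rudin--Shapiro and Baum--Sweet continued fractions, and of all folded continued fractions. Bugeaud \cite{Bu} then dealt with all sequences of linear complexity, and Stephan \cite{St} has recently refined his result quantitatively.

These theorems concern one number at a time. One expects much more, namely that continued fractions built by unrelated rules satisfy no algebraic relation. The arguments just mentioned give no information on this, since they apply the Subspace Theorem to linear forms whose coefficients must be algebraic. Classical independence results concern rapidly growing partial quotients, as in \cite{Bun}, or numbers which happen to be values of Mahler functions. For expansions in integer bases, Adamczewski and Faverjon \cite{AF} have obtained far-reaching theorems by Mahler's method. They rest on linear functional equations, and a continued fraction does not depend linearly on its partial quotients.

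We prove three results in this direction. Let $\M$ be the field generated by all real numbers whose continued fraction, or whose expansion in some integer base, is automatic or is produced by a morphism under which all letters grow at the same exponential rate.

First, \emph{the folded continued fractions whose folding instructions are not eventually periodic, on all two-letter alphabets together, form an algebraically independent family, even over $\M$} (Theorem \ref{folded}). Their transcendence is Theorem 6.1 of \cite{ABD}. The excluded ones are automatic, so they belong to $\M$. Second, \emph{an expansion of linear complexity without arbitrarily high powers is morphic, or its value is transcendental over $\M$} (Theorem \ref{main} and Corollary \ref{complexity}). Third, \emph{the subfields of $\M$ attached to pairwise multiplicatively independent growth rates are algebraically independent} (Theorem \ref{cobham}).

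The main tool is a closing lemma (Theorem \ref{closing}). It says that an algebraic relation between expansions of low complexity remains \emph{exactly} true when the large-scale structure of these expansions is replaced by one of its limits. A single relation thus has many nearby solutions, and it can be differentiated in the direction of these solutions. The proof does not use the Subspace Theorem. The method does not touch Khintchine's question, nor does it determine the relations between morphic continued fractions having the same growth rate.

Section 2 contains the statements of the two general criteria. Section 3 gives the underlying Diophantine result. The closing lemma and the first criterion are proved in Section 4, and the second criterion in Section 5. Section 6 applies them to Davison's continued fractions, and Section 7 treats folded continued fractions.

\section{The independence criteria}

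By an \emph{expansion} we mean an infinite word $\ba=a_1a_2\ldots$ on a finite alphabet, together with one of two ways of reading it. Either the letters are positive integers and the \emph{value} of $\ba$ is $[0;a_1,a_2,\ldots]$, or they lie in $\{0,\ldots,b-1\}$ for a given $b\ge2$ and the value is $\sum a_\ell b^{-\ell}$. We write $|W|$ for the length of a finite word and $p(n)$ for the number of factors of length $n$ of $\ba$. The known criterion is due to Adamczewski and Bugeaud \cite{AB1} for integer bases and to Bugeaud \cite{Bu} for continued fractions.

\begin{theoremA}
If an expansion is not eventually periodic and $\liminf p(n)/n$ is finite, then its value is transcendental.
\end{theoremA}

A word is \emph{morphic} if it is the image, under a morphism, of an infinite fixed point obtained by iterating a morphism on a letter. Given $\lambda>1$, we call $\ba$ \emph{$\lambda$-morphic} if $\ba=\varphi(\bw)$ and $\sigma(\bw)=\bw$, where $\varphi$ and $\sigma$ are non-erasing morphisms defined on a finite alphabet and $|\sigma^n(i)|\asymp\lambda^n$ for every letter $i$. Every $k$-automatic word is $k$-morphic. A word produced by a primitive morphism is $\lambda$-morphic, with $\lambda$ the Perron eigenvalue. We refer to \cite{AS} for these notions. The field $\M$ is the field generated over $\Q$ by the values of all $\lambda$-morphic expansions, for all $\lambda>1$.

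We say that \emph{Condition $(\sharp)$} holds for $\ba$ if there are a positive integer $C$ and infinitely many $n$ such that:
\begin{itemize}
\item[(i)] $p(2n)\le Cn$;
\item[(ii)] two distinct occurrences in $\ba$ of a word of length $n$ start at least $n/C$ places apart.
\end{itemize}
By (ii), such a word is not eventually periodic.

\begin{theorem}\label{main}
If an expansion satisfies Condition $(\sharp)$ and is not morphic, then its value is transcendental over $\M$.
\end{theorem}

Two occurrences of a word of length $n$ at distance $L$ produce a power of exponent $1+n/L$. Hence (ii) is automatic when the exponents of the powers occurring in $\ba$ are bounded, and we get the following form of Theorem A over $\M$.

\begin{corollary}\label{complexity}
Let $\ba$ be a non-morphic expansion which does not contain arbitrarily high powers. If its value is algebraic over $\M$, then $p(n)/n$ tends to infinity.
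\end{corollary}

Aperiodic linearly recurrent words have linear complexity and bounded powers \cite{DHS}. So a linearly recurrent expansion whose value is algebraic over $\M$ is morphic.

The second criterion concerns the structure of $\M$ itself.

\begin{theorem}\label{cobham}
Let $\lambda_1,\ldots,\lambda_s>1$ be pairwise multiplicatively independent. For each $i$, let $\bxi_i$ be a finite tuple of values of $\lambda_i$-morphic expansions which is algebraically independent over $\Q$. Then the whole tuple $(\bxi_1,\ldots,\bxi_s)$ is algebraically independent over $\Q$.
\end{theorem}

For instance, by Theorem A, the Thue--Morse, Fibonacci and Tribonacci continued fractions are algebraically independent. For numbers automatic in integer bases, the result is due to Adamczewski and Faverjon \cite{AF}. Their purity theorem also applies to morphic digit sequences, under admissibility and regularity assumptions.

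\section{Rational points on analytic hypersurfaces}

We use two groups of complex variables $\bx$ and $\bt$. Let $F$ be holomorphic near a point $u_\infty=(\bx_\infty,0)$, and write $F=\sum_e F_e(\bx)\bt^e$. We call $F$ \emph{tame} at $u_\infty$ if there are $\delta\in\Q[\bx]$ with $\delta(\bx_\infty)\ne0$ and an integer $c\ge1$ such that each $F_e$ is a polynomial in $\bx$ and $1/\delta$, with rational coefficients and of degree at most $c(|e|+1)$. Tame functions form a $\Q$-algebra.

A sequence of rational points is \emph{generic} if every polynomial over $\Q$ which vanishes at infinitely many of its terms vanishes at all of them. By Noetherianity, every sequence has a generic subsequence.

\begin{theorem}\label{zero}
Let $F$ be tame at $u_\infty$, let $N_n\to\infty$, and let $u_n=(\bx_n,\bt_n)$ be rational points tending to $u_\infty$. Assume that the coordinates of $u_n$ have a common denominator $e^{O(N_n)}$, and that
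\[
\|\bt_n\|\le e^{-N_n},\qquad \frac{\log|F(u_n)|}{N_n}\longrightarrow-\infty,
\]
where $\log0=-\infty$. Then $F(u_n)=0$ for all large $n$. If moreover $(u_n)$ is generic, with Zariski closure $Z$, then for all large $n$ the point $u_n$ is smooth on $Z$ and $F$ vanishes on a neighbourhood of $u_n$ in $Z(\C)$.
\end{theorem}

The model for this statement is a theorem of Corvaja and Zannier \cite{CZ} on $S$-unit points tending to the origin. Here the points need not be $S$-units, and their limit may be transcendental. The proof is a dimension count in the spirit of Mahler's auxiliary function \cite{Mah}.

\begin{proof}
The first assertion follows from the second by passing to subsequences. So let $(u_n)$ be generic. The ideal $\mathfrak p$ of $Z$ in $\Q[\bx,\bt]$ is prime, and only finitely many $u_n$ are singular on $Z$. Put $j=\dim Z$. The germ of $Z(\C)$ at $u_\infty$ is a finite union of irreducible analytic germs of dimension $j$. It suffices to show that $F$ vanishes on each such germ $S$ which contains $u_n$ for infinitely many $n$. Indeed, for large $n$ the point $u_n$ lies on one of these, and an analytic subset of $Z(\C)$ of pure dimension $j$ contains a neighbourhood of every smooth point of $Z$ through which it passes.

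Let $R$ be the local analytic ring of $S$, which is a Noetherian domain, and let $I$ be the ideal generated by the variables $\bt$. By genericity, the ring $\mathcal A=(\Q[\bx,\bt]/\mathfrak p)[1/\delta]$ embeds in $R$. Let $\mathcal A_D$ be the image in $\mathcal A$ of the polynomials of degree at most $D$ in $\bx,1/\delta,\bt$. Then $\dim_\Q\mathcal A_D\asymp(D+1)^j$.

If $P\in\mathcal A_D$ is non-zero, then $P(u_n)$ is a non-zero rational number for large $n$. Bounding its denominator gives $|P(u_n)|\gg_P e^{-C_1DN_n}$, with $C_1\ge1$ independent of $P$ and $D$. On the other hand, an element of $FR+I^T$ is $O(e^{-TN_n})$ at the points $u_n$ of $S$. Therefore
\begin{equation}\label{liouville}
\mathcal A_D\cap(FR+I^T)=\{0\}\qquad\text{if }T>C_1D.
\end{equation}

Suppose that $F\ne0$ in $R$. By the Artin--Rees lemma, there is $k\ge1$ with $FR\cap I^{T+k}\subset FI^T$ for all $T$. As $R$ is a domain, $FG\in I^{T+k}$ implies $G\in I^T$.

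Let $\mathcal V(M,T)$ be the $\Q$-subspace of $R/I^T$ spanned by the elements $g\,\bt^e$, where $g$ is a polynomial over $\Q$ in $\bx,1/\delta$ of degree at most $c|e|+M$. Only the indices with $|e|<T$ matter, so its dimension $d(M,T)$ satisfies
\begin{equation}\label{upper}
d(M,T)\le\dim_\Q\mathcal A_{M+(c+1)T}\ll(M+T+1)^j.
\end{equation}
By tameness, multiplication by $F$ maps $\mathcal V(M,T+k)$ to $\mathcal V(M+c,T+k)$. Its kernel lies in the kernel of the projection onto $\mathcal V(M,T)$, so its rank is at least $d(M,T)$. If $D\le M$ and $C_1D<T+k$, then $\mathcal A_D$ injects into its cokernel, by \eqref{liouville}. Under these conditions,
\[
d(M+c,T+k)-d(M,T)\ge\dim_\Q\mathcal A_D.
\]
Take $M=ci$, $T=ki$ and $D=\lfloor i/C_1\rfloor$, and sum over $0\le i<L$. We obtain $d(cL,kL)\gg L^{j+1}$, which contradicts \eqref{upper}.
\end{proof}

\section{A closing lemma for algebraic relations}

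For $u=(x,y,t)\in\C^3$, set
\[
f_u(z)=x+\frac{tz}{1+yz}.
\]
Let $\Delta$ be the open disc of centre $1/2$ and radius $1$. Let $\mathcal D$ be the set of $u$ such that $1+yz\ne0$ and $f_u(z)\in\Delta$ for all $z\in\overline\Delta$. It is open and contains $[0,1]^2\times\{0\}$. For $u,u'\in\mathcal D$ we have $f_u\circ f_{u'}=f_{u''}$, where
\begin{equation}\label{comp}
u''=\Bigl(f_u(x'),\ y'+\frac{t'y}{1+yx'},\ \frac{tt'}{(1+yx')^2}\Bigr)\in\mathcal D.
\end{equation}

To a finite word $W$ we attach a rational triple $u(W)=(x(W),y(W),t(W))$. For a continued fraction, let $K(W)$ be the denominator of $[0;W]$, let $\overline W$ be the mirror image of $W$, and put
\[
u(W)=\bigl([0;W],\ [0;\overline W],\ (-1)^{|W|}K(W)^{-2}\bigr).
\]
In base $b$, put $u(W)=(0.W,\,0,\,b^{-|W|})$. In both cases $f_{u(W)}$ sends the value of any word $\ba$ to that of $W\ba$. For long words on a fixed alphabet, $u(W)$ lies in $\mathcal D$, has denominator $e^{O(|W|)}$, and satisfies $-\log|t(W)|\asymp|W|$.

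For an infinite word $\bw$ on $\{1,\ldots,r\}$ and $(u_1,\ldots,u_r)\in\mathcal D^r$, define
\[
\Xi_\bw(u_1,\ldots,u_r)=\lim_{k\to\infty}f_{u_{w_1}}\circ\cdots\circ f_{u_{w_k}}(0).
\]
If $\tau$ is a morphism sending all letters to long words, then the value of $\tau(\bw)$ is $\Xi_\bw(u(\tau(1)),\ldots,u(\tau(r)))$. In applying Section 3, the coordinates $x_i,y_i$ play the role of $\bx$.

\begin{lemma}\label{tame}
The function $\Xi_\bw$ is holomorphic on $\mathcal D^r$, and tame at every point of $\mathcal D^r$ where $t_1=\cdots=t_r=0$.
\end{lemma}

\begin{proof}
For parameters in a compact subset of $\mathcal D^r$, the maps $f_{u_i}$ send $\Delta$ into a fixed compact subset of $\Delta$. They are thus uniform contractions for the Poincar\'e metric, and the limit is locally uniform.

The polynomial $\delta=\prod_{i,i'}(1+y_ix_{i'})$ does not vanish on $\mathcal D^r$. Write $\Xi_\bw=x_{w_1}+\Theta_\bw$. Let $\bw=i\bw'$, let $i'$ be the first letter of $\bw'$, and put $g=1/(1+y_ix_{i'})$. Then
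\[
\Theta_\bw=t_i\,g\,(x_{i'}+\Theta_{\bw'})\sum_{l\ge0}(-y_i\,g\,\Theta_{\bw'})^l.
\]
The element $g$ has degree less than $d=2r^2$ in $\bx,1/\delta$. An induction on $|e|\ge1$, for all words $\bw$ at once, now shows that the coefficient of $\bt^e$ in $\Theta_\bw$ is a polynomial over $\Q$ in $\bx,1/\delta$ of degree at most $2d|e|-d$.
\end{proof}

\begin{theorem}\label{closing}
Let $\ba_1,\ldots,\ba_m$ be expansions with values $\alpha_1,\ldots,\alpha_m$, and let $N_n\to\infty$. Suppose that $\ba_i=\tau_{i,n}(\bw_{i,n})$ for all $i$ and $n$, where the morphisms $\tau_{i,n}$ act between fixed finite alphabets and send every letter to a word of length $\asymp N_n$. Suppose that $\bw_{i,n}$ tends to a word $\bw_i$, and let $\alpha_{i,n}$ be the value of $\tau_{i,n}(\bw_i)$. Then every polynomial $P$ over $\Q$ which vanishes at $(\alpha_1,\ldots,\alpha_m)$ vanishes at $(\alpha_{1,n},\ldots,\alpha_{m,n})$ for all large $n$.
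\end{theorem}

Limits of a chain of expansions already appear in the work of Loxton and van der Poorten \cite{LvdP} on Mahler's method.

\begin{proof}
Put $F=P(\Xi_{\bw_1},\ldots,\Xi_{\bw_m})$, with separate variables for each $i$. Let $u_n$ be the point formed by the triples $u(W)$, where $W$ runs through the images of the letters under $\tau_{1,n},\ldots,\tau_{m,n}$. Then $F(u_n)=P(\alpha_{1,n},\ldots,\alpha_{m,n})$. The words $\ba_i$ and $\tau_{i,n}(\bw_i)$ have a common prefix whose length, divided by $N_n$, tends to infinity. Hence $N_n^{-1}\log|F(u_n)|\to-\infty$. Every subsequence of $(u_n)$ has a further subsequence converging to a point at which $F$ is tame, by Lemma \ref{tame}. We conclude by Theorem \ref{zero}, applied with a small constant multiple of $N_n$.
\end{proof}

The last step of the next proof follows the idea of Durand's characterization of substitutive words by derived sequences \cite{Du1}.

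\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\ba$ satisfies Condition $(\sharp)$ and that its value $\alpha$ is algebraic over $\M$. We show that $\ba$ is morphic.

For each $n$ given by Condition $(\sharp)$, choose $h$ with $n\le h<2n$ and $p(h+1)-p(h)\le C$. The Rauzy graph of order $h$ has the factors of length $h$ as vertices and those of length $h+1$ as arcs, and $\ba$ describes an infinite path in it. Mark the initial vertex of this path, and every vertex with at least two outgoing arcs. At most $C+1$ vertices are marked, and at most $2C+1$ arcs leave them. As $\ba$ is not eventually periodic, any $p(h)+1$ consecutive vertices of the path include a marked one.

Cut the path at the marked vertices. Each resulting segment has length at most $Cn+1$ and is determined by its first arc. Numbering the different segments, we obtain a word $\bv_n$ on $\{1,\ldots,2C+1\}$ with $\ba=\pi_n(\bv_n)$, where $\pi_n$ replaces a segment by the first letters of its arcs. Any $C+1$ consecutive segments visit some marked vertex twice, so their total length is at least $n/C$, by (ii).

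Passing to a subsequence, we may assume that the set of factors of length $C+1$ of $\bv_n$ does not depend on $n$, and that $\bv_n$ tends to a word $\bv$. Grouping the letters of $\bv_n$ in blocks of length $C+1$ gives a factorization of $\ba$ as in Theorem \ref{closing}, with $N_n=n$.

There are values $\xi_1,\ldots,\xi_m$ of $\lambda_i$-morphic expansions $\varphi_i(\bw_i)$, and a polynomial $P$ over $\Q$, such that $P(\xi_1,\ldots,\xi_m,Y)$ is non-zero and vanishes at $Y=\alpha$. For these expansions we use the morphisms $\varphi_i\sigma_i^l$, with $l=\lfloor\log n/\log\lambda_i\rfloor$, and the constant words $\bw_i$. Theorem \ref{closing} leaves the $\xi_i$ unchanged. It shows that, for large $n$, the value of $\pi_n(\bv)$ is a root of $P(\xi_1,\ldots,\xi_m,Y)$. These roots tend to $\alpha$, so they are eventually equal to $\alpha$. Since $\alpha$ is irrational, $\pi_n(\bv)=\ba$.

Two consecutive letters of $\bv$ also occur consecutively in $\bv_n$, so $\bv$ describes an infinite path in the Rauzy graph. Such a path is determined by the word it spells. Therefore $\bv_n=\bv$ for all large $n$ in our subsequence.

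Fix such an $n$ and a much larger one, $n'$. A segment at level $n'$ determines the arcs of level $n$ at the same positions, because these are prefixes of its own arcs. It thus determines the list of segments of level $n$ which start inside it. This defines a morphism $\sigma$ with $\sigma(\bv_{n'})=\bv_n$, that is, $\sigma(\bv)=\bv$. If $n'$ is large enough, $\sigma$ at least doubles the length of every factor of length $C+1$. Let $U$ be the prefix of $\bv$ of that length. Then $\sigma(U)=UU'$ and $\bv=UU'\sigma(U')\sigma^2(U')\cdots$. Adjoin a letter $0$, and put $\sigma(0)=0U'$ and $\pi_n(0)=\pi_n(U)$. Then $\ba=\pi_n(\sigma^\infty(0))$ is morphic.
\end{proof}

\section{Morphic continued fractions}

For morphic expansions, Theorem \ref{closing} produces no new solution, and we need the second assertion of Theorem \ref{zero}. It applies only when all blocks have comparable lengths. To pass from there to blocks of very different lengths we use a recurrence argument; Ramsey-type arguments serve a related purpose in \cite{AF}. We also use quantifier elimination, and the fact that a semialgebraic set defined over $\Q$ has finitely many connected components, each semialgebraic over $\Q$ and containing a point with algebraic coordinates \cite{BPR}.

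\begin{proof}[Proof of Theorem \ref{cobham}]
We argue by induction on $s$, the case $s=1$ being empty. Let $P$ be a polynomial over $\Q$ with $P(\bxi_1,\ldots,\bxi_s)=0$. For each expansion involved, fix the data $\varphi,\sigma,\bw$. For $\bn\in\Z_{\ge1}^s$, let $u_\bn$ be the point formed by the triples $u(\varphi\sigma^{n_i}(l))$, where $l$ runs through the letters and $i$ is the index of the tuple to which the expansion belongs. Composing each $\varphi$ with a power of $\sigma$, we may assume that all $u_\bn$ lie in a power $\Omega$ of $\mathcal D$. Substituting the functions $\Xi_\bw$ into $P$ gives a function $F$ on $\Omega$ which vanishes at every $u_\bn$. By \eqref{comp}, the morphisms $\sigma^{d_i}$ define rational maps $T_{\mathbf d}:\Omega\to\Omega$ over $\Q$, without poles on $\Omega$, such that
\[
T_{\mathbf d}(u_\bn)=u_{\bn+\mathbf d},\qquad F\circ T_{\mathbf d}=F.
\]

\emph{An invariant variety.} For $\kappa>0$, let $B_\kappa$ be the set of $\bn$ with $|n_i\log\lambda_i-n_1\log\lambda_1|<\kappa$ for all $i$. It is non-empty by Dirichlet's theorem, and $B_\kappa+B_\kappa\subset B_{2\kappa}$. So the ultrafilters on $\Z_{\ge1}^s$ containing every $B_\kappa$ form a non-empty compact semigroup. By the Ellis--Numakura lemma \cite{HS}, one of them, $\omega$, is idempotent. It is non-principal, and for every $G\in\omega$ there is $\mathbf d$ with $\{\bn:\bn+\mathbf d\in G\}\in\omega$.

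The polynomials over $\Q$ which vanish at $u_\bn$ for $\omega$-almost all $\bn$ form a prime ideal. Let $Z$ be its zero set. The property above, with $G=\{\bn:u_\bn\in Z\}$, gives $\mathbf d$ such that $T=T_{\mathbf d}$ maps $Z\cap\Omega$ into itself. Since there are only countably many polynomials over $\Q$, we can select in $G\cap B_1$ a sequence tending to infinity along which the points $u_\bn$ converge and are generic with closure $Z$. Theorem \ref{zero} applies to it. We obtain $\bn$ such that $u_\bn$ is a smooth point of $Z$ near which $F$ vanishes on $Z$.

\emph{A semialgebraic set of zeros.} The Zariski closures of the sets $T^k(Z\cap\Omega)$ decrease, so they equal a fixed variety $Z'$ for all large $k$. Consider the real smooth points of $Z'$ in $\Omega$, and the connected components of this set on which $F$ vanishes identically. Let $\mathcal C$ be the closure in $\Omega$ of their union. It is semialgebraic over $\Q$, and $F=0$ on $\mathcal C$.

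For large $k$, the map $T^k$ is a submersion from $Z$ to the smooth locus of $Z'$, outside a proper algebraic subset of $Z$. The real points of $Z$ outside this subset accumulate at $u_\bn$. Those close to $u_\bn$ are sent into $\mathcal C$, because a submersion is open and $F\circ T^k=F$. Thus $u_{\bn+k\mathbf d}\in\mathcal C$ for all large $k$.

\emph{Separation of scales.} The numbers $\lambda_i^{d_i}$ are distinct. After renumbering, $\mu=\lambda_s^{d_s}$ exceeds the maximum $\mu'$ of the others. Write $u_{\bn+k\mathbf d}=(u'_k,u''_k)$, where $u''_k$ gathers the coordinates attached to $\bxi_s$. The point $u'_k$ has denominator $e^{O(\mu'^k)}$, while $-\log\|\bt''_k\|\gg\mu^k$. Let $\mathcal B$ be an arbitrarily small closed real box with rational vertices, inside the relevant power of $\mathcal D$, which contains $u''_k$ for infinitely many $k$. We keep only these $k$. The function
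\[
g(u')=\min\{\|\bt''\|^2:\ u''\in\mathcal B,\ (u',u'')\in\mathcal C\}
\]
is semialgebraic over $\Q$ on its domain. Hence $g(u'_k)$ is a root of a non-zero polynomial $H(u'_k,Y)$, where $H$ belongs to a fixed finite set of polynomials over $\Q$. If $g(u'_k)\ne0$, it follows that $-\log g(u'_k)\ll\mu'^k$. As $g(u'_k)\le\|\bt''_k\|^2$, we get $g(u'_k)=0$ for large $k$.

So $\mathcal C$ contains a point $(u'_k,u'')$ with $u''\in\mathcal B$ and $\bt''=0$, and we may take $u''$ algebraic. When $\bt''=0$, each function $\Xi_\bw$ of the last group reduces to the coordinate $x_{w_1}$. Thus $P(\bxi_1,\ldots,\bxi_{s-1},\boldsymbol\gamma)=0$ for algebraic tuples $\boldsymbol\gamma$ arbitrarily close to $\bxi_s$. By the induction hypothesis, the polynomial $P(\,\cdot\,,\boldsymbol\gamma)$ is zero for each of them. By continuity $P(\,\cdot\,,\bxi_s)$ is zero, and so $P=0$.
\end{proof}

\section{Davison's continued fractions}

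For an irrational $\theta$ in $(0,1)$ and an integer $k\ge2$, put
\[
d_\ell=1+(\lfloor\ell\theta\rfloor\bmod k),\qquad \alpha_{k,\theta}=[0;d_1,d_2,\ldots].
\]
The case $k=2$ was introduced in \cite{Da}. Theorem 4.1 of \cite{ABD} asserts that all these numbers are transcendental. Our two criteria give the following.

\begin{theorem}\label{davison}
The number $\alpha_{k,\theta}$ lies in $\M$ if $\theta$ is quadratic, and is transcendental over $\M$ otherwise. Moreover, suppose that $\theta_0$ is not quadratic and that $\theta_1,\ldots,\theta_s$ generate distinct quadratic fields. Then $\alpha_{k_0,\theta_0},\ldots,\alpha_{k_s,\theta_s}$ and any one non-quadratic automatic continued fraction are algebraically independent.
\end{theorem}

\begin{proof}
Let $p_j/q_j$ be the convergents of $\theta$, and let $\|\cdot\|$ be the distance to the nearest integer. Let $\mathbf s$ be the Sturmian word with letters $s_\ell=\lfloor(\ell+1)\theta\rfloor-\lfloor\ell\theta\rfloor$. As $s_\ell\equiv d_{\ell+1}-d_\ell$ modulo $k$, a factor of length $n$ of $\mathbf d=d_1d_2\ldots$ determines a factor of length $n-1$ of $\mathbf s$. It is in turn determined by that factor and its own first letter. Hence $p(n)\le kn$.

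Take $n=q_j+q_{j-1}$ with $j$ large, and suppose that a factor of length $n$ of $\mathbf d$ occurs twice at distance $L$. Then $\lfloor(\ell+L)\theta\rfloor-\lfloor\ell\theta\rfloor$ is constant for $n$ consecutive values of $\ell$. The corresponding points $\ell\theta$ therefore avoid, modulo $1$, a half-open arc of length $\|L\theta\|$. By the three-distance theorem, their gaps are $\|q_{j-1}\theta\|$ and $\|q_j\theta\|$. So $\|L\theta\|<\|q_{j-1}\theta\|$, whence $L\ge q_j\ge n/2$. This proves Condition $(\sharp)$.

Suppose that $\mathbf d$ is morphic. Then so is $\mathbf s$, its image under a finite transducer \cite[Section 7.9]{AS}. A uniformly recurrent morphic word has only finitely many derived sequences with respect to its prefixes \cite[Theorem 2]{Du2}. For large $j$, the prefix of $\mathbf s$ of length $q_j+q_{j-1}-2$ has two return words, of lengths $q_j$ and $q_{j-1}$, containing $p_j$ and $p_{j-1}$ ones (see \cite{ArBr}). The ratio $\phi$ of their frequencies satisfies $\theta=(\phi p_j+p_{j-1})/(\phi q_j+q_{j-1})$, so it is the corresponding complete quotient of $\theta$. Thus $\theta$ has finitely many complete quotients and is quadratic. For non-quadratic $\theta$, Theorem \ref{main} therefore applies.

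If $\theta$ is quadratic, then $\mathbf s$ is a non-erasing morphic image of a fixed point $\bw$ of a primitive binary morphism $\sigma$, whose incidence matrix is unimodular with eigenvalues in $\Q(\theta)$. Replace $\sigma$ by a power whose incidence matrix is the identity modulo $k$. Attach to each letter of $\bw$ the numbers, modulo $k$, of occurrences of the two letters before it. The new word is fixed by a morphism with the same lengths as $\sigma$, and $\mathbf d$ is a non-erasing morphic image of it. So $\mathbf d$ is $\lambda$-morphic for a unit $\lambda>1$ of $\Q(\theta)$. Such units from distinct quadratic fields, together with any integer greater than $1$, are pairwise multiplicatively independent. The last assertion now follows from Theorem A, Theorem \ref{cobham} and the first assertion.
\end{proof}

\section{Folded continued fractions}

Let $a<b$ be positive integers and put $c=(b-a)/2$. Given a sequence of \emph{instructions} $\beps=(\eps_n)_{n\ge0}$ in $\{+1,-1\}$, set $e_n=\frac{a+b}2+c\eps_n$ and let $e_n^*$ be the other letter of $\{a,b\}$. Starting from empty words $V_0$ and $W_0$, define
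\[
V_{n+1}=V_n\,e_n\,W_n,\qquad W_{n+1}=V_n\,e_n^*\,W_n.
\]
Thus $W_n$ is the mirror image of $V_n$ with $a$ and $b$ exchanged. The limit of the words $V_n$ is a paperfolding word, and we call its value $\xi=\xi(a,b,\beps)$ a \emph{folded continued fraction}. We write $\xi^*=\xi(a,b,-\beps)$. The word is $2$-automatic exactly when $\beps$ is eventually periodic \cite[Section 6.5]{AS}. In the other case we call $\beps$ \emph{aperiodic}.

\begin{theorem}\label{folded}
The numbers $\xi(a,b,\beps)$, where $a<b$ run through the positive integers and $\beps$ through the aperiodic sequences of instructions, are algebraically independent over $\M$.
\end{theorem}

The analogue in an integer base is false, since the value is then an affine function of $\beps$. The same holds for the differently defined folded continued fractions of \cite{vdPS}.

We first measure the effect of changing a remote instruction. We then prove the theorem under an assumption on L\'evy constants, and finally show that this assumption always holds.

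\subsection{Changing an instruction}

For $n\ge1$, put
\[
X_n=cK(V_n),\quad Y_n=cK(W_n),\quad Q_n=X_nY_n,\quad A_n=X_n^{-2},\quad B_n=Y_n^{-2},
\]
\[
s_n=\frac1c\Bigl(\frac{a+b}2+y(V_n)+x(W_n)\Bigr),\qquad
r_n=\frac1c\Bigl(\frac{a+b}2+y(W_n)+x(V_n)\Bigr).
\]
We have $X_n,Y_n\in\frac12\Z$ and $Q_nr_n\in\frac14\Z$. The numbers $s_n$ and $r_n$ exceed $1$ and tend to
\[
v=\frac1c\Bigl(\frac{a+b}2+\xi+\xi^*\Bigr)>1.
\]
For words $V,W$ of odd length and a letter $e$, setting $z=e+y(V)+x(W)$, we have
\[
K(VeW)=K(V)K(W)z,\quad x(VeW)=x(V)-\frac1{K(V)^2z},\quad y(VeW)=y(W)-\frac1{K(W)^2z}.
\]
It follows that
\begin{equation}\label{rec}
\begin{aligned}
X_{n+1}&=Q_n(s_n+\eps_n),&\qquad s_{n+1}&=r_n-\frac{A_n}{s_n-\eps_n}-\frac{B_n}{s_n+\eps_n},\\
Y_{n+1}&=Q_n(s_n-\eps_n),&\qquad r_{n+1}&=r_n-\frac{A_n}{s_n+\eps_n}-\frac{B_n}{s_n-\eps_n}.
\end{aligned}
\end{equation}
With $J(s)=s^2-1$, this gives
\begin{equation}\label{rec2}
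Q_{n+1}=Q_n^2J(s_n),\qquad Q_{n+1}(s_{n+1}-r_{n+1})=2\eps_n(X_n^2-Y_n^2).
\end{equation}

The limit $\beta=\lim2^{-n-1}\log Q_n$ exists and is positive. It is the common L\'evy constant of $\xi$ and $\xi^*$. Put $\eta_n=\exp(-2^{n+1}\beta)$, so that $\eta_{n+1}=\eta_n^2$, and
\[
G_n=\log\frac{J(s_{n+1})J(r_{n+1})}{J(r_n)^2},\qquad E_n=\sum_{k\ge0}2^{-k-1}G_{n+k}.
\]
When $n$ increases by one, the quantity $Q_n^2J(s_n)J(r_n)$ is squared and then multiplied by $e^{G_n}$. Hence
\begin{equation}\label{levy}
\exp(2^{n+2}\beta)=\eta_n^{-2}=Q_n^2\,J(s_n)J(r_n)\,e^{E_n}.
\end{equation}
Since $E_n\to0$, we deduce from \eqref{rec} and \eqref{levy} that
\begin{equation}\label{est}
\begin{gathered}
Q_n\sim\frac1{J(v)\eta_n},\qquad \frac{X_n}{Y_n}\sim\frac{v+\eps_{n-1}}{v-\eps_{n-1}},\qquad A_n\asymp B_n\asymp\eta_n,\\
r_n=v+O(\eta_n),\qquad s_n=v+O(\eta_{n-1}).
\end{gathered}
\end{equation}

Let $\zeta(s,r,A,B)\in\C^8$ be the vector of the quotients $A/((s\pm1)(r\pm1))$ and $B/((s\pm1)(r\pm1))$, for all choices of signs. Put $\zeta_n=\zeta(s_n,r_n,A_n,B_n)$.

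\begin{lemma}\label{series}
To every sequence of signs $\bff$ one can attach a power series $E_\bff(\zeta)$ with rational coefficients, convergent on a polydisc independent of $\bff$, with the following properties. We have $E_n=E_\bff(\zeta_n)$ whenever $\bff=(\eps_n,\eps_{n+1},\ldots)$ and $\zeta_n$ lies in this polydisc. If $\bff$ and $\bff'$ have the same first $k$ terms, then $|E_\bff(\zeta)-E_{\bff'}(\zeta)|\ll(C\|\zeta\|)^{2^k}$, with absolute constants.
\end{lemma}

\begin{proof}
For $i=\pm1$, each of the ratios $(s_{n+1}+i)/(r_n+i)$ and $(r_{n+1}+i)/(r_n+i)$ equals $1$ minus the sum of two coordinates of $\zeta_n$. So $G_n=G(\zeta_n)$, for a convergent series $G$ over $\Q$ with $G(0)=0$. By \eqref{rec}, each coordinate of $\zeta_{n+1}$ is a product of two coordinates of $\zeta_n$ divided by two of these ratios. So $\zeta_{n+1}=\Gamma_{\eps_n}(\zeta_n)$, where $\Gamma_{+1}$ and $\Gamma_{-1}$ are rational maps over $\Q$ which vanish to order two at the origin. The series
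\[
E_\bff=\sum_{k\ge0}2^{-k-1}\,G\circ\Gamma_{f_{k-1}}\circ\cdots\circ\Gamma_{f_0}
\]
has the required properties, since its term of index $k$ is $O((C\|\zeta\|)^{2^k})$.
\end{proof}

In the next lemma, primes refer to the instructions $\beps'$, and the estimates are uniform in $\beps'$.

\begin{lemma}\label{variation}
Fix $a,b,\beps$. Let $\beps'$ first differ from $\beps$ at the index $\nu$, and put $n=\nu+1$. As $\nu\to\infty$, we have
\begin{equation}\label{dxi}
\xi'-\xi\sim-\frac{2c\eps_\nu}{J(v)}A_\nu,\qquad (\xi^*)'-\xi^*\sim\frac{2c\eps_\nu}{J(v)}B_\nu,
\end{equation}
\begin{equation}\label{dbeta}
2^{n+2}(\beta'-\beta)=2\eta_n^2\Bigl(\frac1{J(r_n)}-\frac1{J(s_n)}\Bigr)\bigl(1+O(\eta_n)\bigr),
\end{equation}
\begin{equation}\label{dbeta2}
2^{n+2}|\beta'-\beta|\sim\frac{32v^2}{(v^2-1)^3}\,\eta_\nu^5.
\end{equation}
\end{lemma}

\begin{proof}
The expansion of $\xi$ begins with $V_\nu e_\nu W_\nu$, so $\xi=x(V_\nu)-cA_\nu/(v+\eps_\nu+o(1))$. The same formula holds for $\xi'$, with $-\eps_\nu$ in place of $\eps_\nu$. This proves the first half of \eqref{dxi}, and exchanging the letters gives the second.

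By \eqref{rec2} and \eqref{est},
\begin{equation}\label{D}
|s_n-r_n|\sim\frac{8v}{J(v)}\,\eta_\nu.
\end{equation}
We now drop the index $n$ from $s,r,A,B$, and put $L_k(s)=(s+1)^{-k}+(s-1)^{-k}$. Taylor's formula and \eqref{rec} give
\begin{equation}\label{G}
G_n=-(A+B)L_1(s)L_1(r)-\frac12L_2(r)\Bigl((A^2+B^2)L_2(s)+\frac{4AB}{J(s)}\Bigr)+O(\eta_n^3),
\end{equation}
\[
G_{n+1}=-AB\,L_2(s)L_1(s_{n+1})L_1(r_{n+1})+O(\eta_n^4),
\]
and $E_n=\frac12G_n+\frac14G_{n+1}+O(\eta_n^4)$. Changing $\eps_n$, or exchanging $A$ and $B$, merely exchanges $s_{n+1}$ and $r_{n+1}$. Hence $E_n=\mathcal E(s,r,A,B)+O(\eta_n^4)$, where $\mathcal E$ does not depend on the instructions and is a symmetric polynomial of degree three in $A,B$, with coefficients analytic in $s,r$. Since $L_1^2=L_2+2/J$ and $L_2=2/J+4/J^2$, its terms of degree at most two add up to
\[
(\text{a function symmetric in $s$ and $r$})-\frac{2AB}{J(s)J(r)^2}.
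\]
Passing from $\beps$ to $\beps'$ exchanges $V_n$ and $W_n$, and so replaces $(s,r,A,B)$ by $(r,s,B,A)$. By \eqref{levy},
\[
2^{n+2}(\beta'-\beta)=E_n'-E_n=\frac{2AB}{J(s)J(r)}\Bigl(\frac1{J(r)}-\frac1{J(s)}\Bigr)+O(\eta_n^3|s-r|+\eta_n^4).
\]
Also $AB/(J(s)J(r))=\eta_n^2(1+O(\eta_n))$, again by \eqref{levy}. In view of \eqref{D}, this yields \eqref{dbeta} and \eqref{dbeta2}.
\end{proof}

We shall apply the lemma to the following perturbations. Given finitely many aperiodic sequences, choose $n_k\to\infty$ such that, for each of them, the tail $(\eps_{n_k},\eps_{n_k+1},\ldots)$ tends to a limit $\bff$. The \emph{$k$-th perturbation} of $\beps$ consists of $\eps_0,\ldots,\eps_{n_k-1}$ followed by $\bff$. If it were equal to $\beps$ for two values of $k$, then $\beps$ would be eventually periodic. So, for large $k$, it first differs from $\beps$ at a finite index $\nu\ge n_k$.

\subsection{Continued fractions with unrelated L\'evy constants}

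\begin{proposition}\label{unrelated}
Let $\xi_1,\ldots,\xi_m$ be folded continued fractions with aperiodic instructions and L\'evy constants $\beta_1,\ldots,\beta_m$. If $\beta_i/\beta_j\notin2^\Z$ for $i\ne j$, then $\xi_1,\xi_1^*,\ldots,\xi_m,\xi_m^*$ are algebraically independent over $\M$.
\end{proposition}

\begin{proof}
A paperfolding word can be written $V_nb_1W_nb_2V_nb_3\cdots$, where $b_1b_2\cdots$ is the paperfolding word with instructions $(\eps_n,\eps_{n+1},\ldots)$. It is therefore a concatenation of the four words $V_na,V_nb,W_na,W_nb$, in an order which depends continuously on this tail. We apply Theorem \ref{closing}, treating the generators of $\M$ as in the proof of Theorem \ref{main}. It shows that every polynomial relation over $\M$ between our $2m$ numbers holds for their $k$-th perturbations, as soon as $k$ is large.

Let $\nu_i$ be the first index at which the $i$-th sequence of instructions is changed. After renumbering and passing to a subsequence, we may assume that $2^{\nu_i}\beta_i$ is always smallest for $i=1$. By hypothesis, the ratios $2^{\nu_i}\beta_i/(2^{\nu_1}\beta_1)$ with $i\ge2$ then exceed a constant greater than $1$. By \eqref{est} and \eqref{dxi}, the displacements of $\xi_i$ and $\xi_i^*$ for $i\ge2$ are negligible compared with those of $\xi=\xi_1$ and $\xi^*=\xi_1^*$. We may also assume that the instruction of $\xi$ of index $\nu_1-1$ has a constant value $\eps$. The displacement of $(\xi,\xi^*)$ then has the limiting direction
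\[
\bigl((v-\eps)^2,\ -(v+\eps)^2\bigr).
\]
In the coordinates $v$ and $w=(\xi-\xi^*)/c$, this is the direction of $(2v,-\eps(v^2+1))$.

Let $L$ be the field generated over $\M$ by the other $2m-2$ numbers. By induction on $m$, these numbers are algebraically independent over $\M$. Let $P$ be a polynomial over $L$ with $P(v,w)=0$. Clear the denominators of its coefficients, apply Taylor's formula to the perturbed solutions, and let $k$ tend to infinity. We get
\[
2v\,\partial_1P(v,w)-\eps(v^2+1)\,\partial_2P(v,w)=0.
\]
Hence the field $L(v,w)$ has a derivation $\partial$, trivial on $L$, with $\partial v=2v$ and $\partial w=-\eps(v^2+1)$. As $\partial v\ne0$, the number $v$ is transcendental over $L$. If $w$ were algebraic over $L(v)$, we would have
\[
\frac{dw}{dv}=-\frac\eps2\Bigl(v+\frac1v\Bigr).
\]
Taking the trace to $L(v)$, we would find that $1/v$ is the derivative of a rational function, which is false. So $v$ and $w$ are algebraically independent over $L$.
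\end{proof}

\subsection{The L\'evy constant determines the folding}

Theorem \ref{folded} follows at once from Proposition \ref{unrelated} and the next statement.

\begin{proposition}\label{rigid}
Let $\xi$ and $\hat\xi$ be folded continued fractions with aperiodic instructions, whose L\'evy constants satisfy $\beta=2^h\hat\beta$ for an integer $h\ge0$. Then $h=0$, the two alphabets coincide, and the two sequences of instructions are equal or opposite.
\end{proposition}

\begin{proof}
A letter with a hat and index $n$ will denote the quantity attached to $\hat\xi$ at level $n+h$. With this convention, $\eta_n$ is the same for both numbers.

\emph{The relation survives perturbation.} Choose $n_k\to\infty$ such that the tails of the two sequences of instructions, from the indices $n_k$ and $n_k+h$ on, tend to limits $\bff$ and $\hat\bff$. By Lemma \ref{series}, the function
\[
F=\hat A\hat B\,J(s)J(r)\,e^{E_\bff(\zeta)}-AB\,J(\hat s)J(\hat r)\,e^{E_{\hat\bff}(\hat\zeta)}
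\]
of $\bx=(s,r,\hat s,\hat r)$ and $\bt=(A,B,\hat A,\hat B)$ is tame at $(v,v,\hat v,\hat v,0)$. Let $u_k$ be the rational point formed by these eight quantities at the index $n_k$. By \eqref{levy}, $F(u_k)$ would vanish if $\bff$ and $\hat\bff$ were replaced by the true tails. So Lemma \ref{series} gives $2^{-n_k}\log|F(u_k)|\to-\infty$, and Theorem \ref{zero} shows that $F(u_k)=0$ for large $k$. By \eqref{levy}, this means that the $k$-th perturbations satisfy $\beta'=2^h\hat\beta'$.

Let $\nu$ and $\hat\nu+h$ be the first indices at which the instructions are changed. From $\beta'-\beta=2^h(\hat\beta'-\hat\beta)$ and \eqref{dbeta2}, we get
\[
2^{-\nu}\eta_\nu^5\,\frac{v^2}{(v^2-1)^3}\sim2^{-\hat\nu}\eta_{\hat\nu}^5\,\frac{\hat v^2}{(\hat v^2-1)^3}.
\]
This forces $\hat\nu=\nu$ for large $k$. Since $v^2/(v^2-1)^3$ is strictly decreasing for $v>1$, it also forces $\hat v=v$.

\emph{An exact equality.} Put $n=\nu+1$ and $D=s_n-r_n$. As $r_n=v+O(\eta_n)$, we have
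\[
\frac1{J(r_n)}-\frac1{J(s_n)}=\frac{D(2v+D)}{J(v)J(v+D)}\bigl(1+O(\eta_n)\bigr),
\]
and the fraction on the right has a simple zero at $D=0$. Comparing \eqref{dbeta} for the two numbers thus gives $\hat D=D(1+O(\eta_n))$. In particular, $\hat r_n-r_n$ and $\hat s_n-s_n$ are $O(\eta_n)$, and \eqref{levy} gives $\hat Q_n=Q_n(1+O(\eta_n))$. Since $|Q_nD|\asymp\eta_\nu^{-1}$, the difference $\hat Q_n\hat D-Q_nD$ tends to zero. By \eqref{rec2} it lies in $\frac12\Z$, so it vanishes for large $k$. Hence
\begin{equation}\label{exact}
|X_l^2-Y_l^2|=|\hat X_l^2-\hat Y_l^2|
\end{equation}
holds for $l=\nu$.

We claim that, for large $l$, the equality \eqref{exact} implies $\{X_l,Y_l\}=\{\hat X_l,\hat Y_l\}$. Write these pairs as $X>Y$ and $\hat X>\hat Y$. By \eqref{levy} and \eqref{est}, we have $\hat X\hat Y=XY(1+O(\eta_{l-1}))$. Together with \eqref{exact}, this gives
\[
(\hat X+i\hat Y)^2=(X+iY)^2\bigl(1+O(\eta_{l-1})\bigr).
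\]
As $X\asymp Y\asymp\eta_{l-1}^{-1}$, the numbers $X-\hat X$ and $Y-\hat Y$ are bounded elements of $\frac12\Z$. They satisfy $(X-\hat X)(X+\hat X)=(Y-\hat Y)(Y+\hat Y)$. The ratio $(X+\hat X)/(Y+\hat Y)$ tends to $(v+1)/(v-1)$, which is irrational by Proposition \ref{unrelated} with $m=1$. So both differences vanish for large $l$, as claimed.

\emph{Descent.} By the claim and \eqref{rec}, the two numbers share the values $Q_{\nu-1}$ and $s_{\nu-1}$. By \eqref{est} and \eqref{G}, the ratio $E_l/\eta_l$ tends to a limit which depends only on $v$. Thus \eqref{levy} gives $\hat r_{\nu-1}-r_{\nu-1}=o(1/Q_{\nu-1})$. Since $Q_lr_l\in\frac14\Z$, they also share $r_{\nu-1}$. Now \eqref{rec2} gives \eqref{exact} for $l=\nu-2$, so they share $\{X_{\nu-2},Y_{\nu-2}\}$. The relations
\begin{equation}\label{back}
Q_{l+1}=Q_l^2J(s_l),\qquad s_{l+1}+r_{l+1}=2r_l-(A_l+B_l)L_1(s_l)
\end{equation}
then show that they share the whole datum $\mathcal S_l=(s_l,r_l,\{X_l,Y_l\})$ for $l=\nu-2$.

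For every $l\ge1$, the datum $\mathcal S_{l+1}$ determines $\mathcal S_l$. Indeed, $\{X_{l+1},Y_{l+1}\}=\{Q_l(s_l\pm1)\}$ gives $Q_l$ and $s_l$. Next, \eqref{rec2} gives $|X_l^2-Y_l^2|$, hence $\{X_l,Y_l\}$, and \eqref{back} gives $r_l$. Since $\nu$ is arbitrarily large, $\hat{\mathcal S}_l=\mathcal S_l$ for all $l\ge1$.

For any folded continued fraction we have $s_1=r_1$, whereas $s_l\ne r_l$ for $l\ge2$, by \eqref{rec2}. Therefore $h=0$. The set $\{X_1,Y_1\}=\{ca,cb\}$ determines $c$, because $cb-ca=2c^2$, and hence it determines $a$ and $b$. Finally, \eqref{rec2} shows that the sign of $s_{l+1}-r_{l+1}$ is $\eps_l\eps_{l-1}$ for every $l\ge1$. The two sequences of instructions are thus equal or opposite.
\end{proof}

\end{document}
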